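# Random Quantum Circuits on Arbitrary Architectures: Unitary Designs of Every Order after Logarithmically Many Connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Circuits of Haar random two-qudit gates serve as substitutes for a uniformly random unitary in benchmarking, quantum advantage experiments, and models of chaotic dynamics. Their layout is often irregular or random. The substitution is justified when the circuit is an approximate unitary $t$-design. In this paper, we show that every layout on $n$ qudits gives a $t$-design with relative error $\epsilon$ once its gates have connected the qudits $O(t\log(2t)\log n+\log(1/\epsilon))$ times. The constant is absolute, and there is no restriction on $t$, on the local dimension, or on the number and order of the gates. This proves, for every order $t$, the logarithmic bound conjectured by Belkin, Allen and Clark. For randomly placed gates, we bound the required circuit size by solving a min-cut problem. Finally, we apply our results to brickwork circuits in any fixed dimension, for which we obtain the additive depth $O(t\log^2(2t)+\log(n/\epsilon))$.

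**Keywords:** Random quantum circuits, unitary designs, relative error, products of projections, connectivity, min-cut.

## I. Introduction

A random unitary $U$ on $n$ qudits defines, for each $t$, the channel $\mathcal E(\rho)=\mathbb E[U^{\otimes t}\rho\,U^{\dagger\otimes t}]$. Let $J$ be this channel for a Haar distributed $U$. Following [2], $U$ is an *$\epsilon$-approximate $t$-design in relative error* if
$$(1-\epsilon)J\preceq\mathcal E\preceq(1+\epsilon)J,\tag{1}$$
where $\preceq$ means that the difference is completely positive. We study (1) for circuits of independent Haar random two-qudit gates placed in an arbitrary layout.

Call a stretch of consecutive gates a *connection* if the pairs on which they act form a connected graph on all $n$ qudits. Belkin, Allen and Clark [3] conjectured, from numerical evidence at $t=2$, that for every $t$ no interaction graph needs more connections than the path, and that the path needs $\Theta(\log n)$. The bounds available for general layouts grow at least linearly in $n$.

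**Contributions.** We prove that (1) holds for every layout with
$$O\big(t\log(2t)\log n+\log(1/\epsilon)\big)\tag{2}$$
connections. This establishes the conjectured $O(\log n)$ bound for every $t$. The order $\log n$ cannot be lowered in general [4]. When gate positions are drawn independently from a weighted graph, the required number of gates is at most (2) divided by the min-cut value, and this is tight for small $\epsilon$. For brickwork circuits in any fixed dimension, we replace the product in (2) by a sum and obtain depth $O(t\log^2(2t)+\log(n/\epsilon))$.

Our constants are very large. In particular, we do not prove the finer assertion of [3] that the path is exactly the slowest graph.

The guiding idea comes from the analysis of consensus by Bajović, Xavier, Moura and Sinopoli [1]. They divide a product of averaging matrices into intervals over which the union of the graphs is connected. Each interval makes progress, and the only lasting obstruction is a cut that no link crosses. A Haar gate, once averaged, is also an averaging operator attached to a link. We track the surviving cuts by a random partition of the qudits, and show that each connection reduces a weighted count of them by a fixed fraction, however long the connection lasts. Each surviving cut can inflate the relative error by a factor of at most $t^{O(t)}$. Interpolating between these two facts gives (2).

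**Review of the literature.** Reference [2] shows that one-dimensional random circuits are designs in polynomial depth. The spectral gap bounds of [5], and then [6], reduce the depth for qubit brickwork circuits to $O(nt+\log(1/\epsilon))$. Reference [7] treats gates sampled from general graphs. Reference [8], the closest to our setting, introduces the count of connections and a picture of merging clusters. Its bound is linear in $n$ and exponential in the number of layers in a connection. All these works pass through a spectral gap, which costs a factor of $n$.

Reference [4] proves anticoncentration, a consequence of (1) for $t=2$, with $O(n\log n)$ gates on the ring and on the complete graph. References [9], [10] obtain designs in logarithmic depth by deleting gates so that the circuit splits into patches; the depth in [9] is $O(t\,\mathrm{polylog}(t)\log(n/\epsilon))$. Restoring deleted gates can make the error worse [11], so these results do not transfer to other layouts. Reference [12] treats several unstructured layouts in the weaker additive error. Purpose-built circuits reach depth $O(t\log t+\log(n/\epsilon))$ in one dimension [13]. Our brickwork bound matches this within a factor $\log t$.

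Our proof also adapts several known techniques. Overlap estimates for Haar projectors appear in [2], [9], with overlaps that grow with $t$. Casimir operators were used for designs in [14], and [6] obtains estimates uniform over representations. Comparing channels through their Choi matrices follows [2]. Lemma 4 is a matrix version of the classical passage from $L^2$ to $L^\infty$ mixing.

**Paper organization.** Section II gives the circuit model. Section III proves (2). Section IV treats random layouts through a min-cut problem. Section V applies the results to brickwork circuits, and Section VI concludes.

## II. Problem setup

**Model for the gates.** Let $V=\{1,\dots,n\}$, $n\ge2$, index qudits of dimension $q\ge2$, and put $d_A=q^{|A|}$ for $A\subseteq V$. Fix $t\ge1$. Let $\mathcal M$ be the space of operators on $(\mathbb C^{d_V})^{\otimes t}$ tensored with an arbitrary finite-dimensional reference space. We use the Hilbert–Schmidt norm on $\mathcal M$ and the induced norm for maps on $\mathcal M$. The symbol $\le$ between self-adjoint operators is the semidefinite order.

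Let $P_A(\rho)=\mathbb E[U^{\otimes t}\rho\,U^{\dagger\otimes t}]$, where $U$ is Haar distributed on the qudits of $A$. Thus $J=P_V$, and $P_\emptyset$ is the identity. For a partition $\mathcal B$ of $V$ into $|\mathcal B|$ blocks, put $P_{\mathcal B}=\prod_{B\in\mathcal B}P_B$. Let $\mathcal S$ be the partition into singletons. Invariance of the Haar measure gives the following.

*Observation 1.* Each $P_A$ is a channel and an orthogonal projector. If $A\subseteq B$, then $P_AP_B=P_BP_A=P_B$. Projectors of disjoint sets commute. Consequently, refining $\mathcal B$ increases the projector $P_{\mathcal B}$, and $P_{\mathcal S}$ commutes with every $P_A$.

**Model for the layout.** The circuit starts with a Haar gate on each single qudit and continues with $M$ *rounds*. Round $m$ is a finite, possibly random, sequence of pairs $e_1,\dots,e_k$, each of which receives an independent Haar gate. With $K_m=P_{e_k}\cdots P_{e_1}$, the channel of the circuit is
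$$\mathcal E=\mathbb E[K_M\cdots K_1]\,P_{\mathcal S}.$$
Let $r_m(\mathcal B)$ be the drop in the number of blocks when we merge all blocks of $\mathcal B$ that are joined by pairs of round $m$.

*Assumption 1.* The rounds are independent, and there is $\beta\in(0,1]$ such that, for all $m$ and $\mathcal B$,
$$\mathbb E\exp(-r_m(\mathcal B))\le\exp\big(-\beta(|\mathcal B|-1)\big).$$

*Example 2 (Fixed layouts).* Suppose that the layout is deterministic and each round is a connection. Then $r_m(\mathcal B)=|\mathcal B|-1$, so $\beta=1$. The rounds may differ from each other and have any length. The initial single-qudit gates are absorbed by later gates and can be omitted.

## III. Number of connections for a design

The following theorem is our main result.

*Theorem 3.* There is an absolute constant $C$ such that, under Assumption 1, for all $n,q\ge2$, $t\ge1$ and $\epsilon\in(0,1)$, the circuit satisfies (1) whenever
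$$M\ge C\beta^{-1}\big(t\log(2t)\log n+\log(1/\epsilon)\big).$$

We prove Theorem 3 through the quadratic estimate
$$\|(\mathcal E-J)\rho\|^2\le\epsilon\,\|J\rho\|^2\quad\text{for all }\rho\ge0\text{ and all reference spaces}.\tag{3}$$
Subsection III-A reduces (1) to (3) and bounds the cost of a cut. Subsections III-B and III-C analyze one gate and one round. Subsection III-D proves (3).

### A. Two consequences of positivity

*Lemma 4.* Let $\mathcal E_1,\mathcal E_2$ be channels of circuits. If $\mathcal E_1$ and the adjoint $\mathcal E_2^\dagger$ satisfy (3), then $\mathcal E=\mathcal E_2\mathcal E_1$ satisfies (1).

*Proof.* The range $\mathcal N$ of $J$ is the $*$-algebra of operators commuting with all $U^{\otimes t}$. Both $\mathcal E$ and $J$ commute with left and right multiplication by elements of $\mathcal N$. Take positive definite $\rho,\xi$, and put $R=J\rho$, $S=J\xi$, and
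$$Z=\big(R^{-1/2}(R^{1/2}SR^{1/2})^{1/2}R^{-1/2}\big)^{1/2}\in\mathcal N.$$
Then $Z^2RZ^2=S$. Hence $\rho'=Z\rho Z$ and $\xi'=Z^{-1}\xi Z^{-1}$ satisfy $J\rho'=J\xi'$, and the squared norm of this operator is $\operatorname{tr}(SR)=\langle\xi,J\rho\rangle$. By the Cauchy–Schwarz inequality,
$$|\langle\xi,(\mathcal E-J)\rho\rangle|=|\langle(\mathcal E_2^\dagger-J)\xi',(\mathcal E_1-J)\rho'\rangle|\le\epsilon\,\langle\xi,J\rho\rangle.$$
By continuity this holds for all $\rho,\xi\ge0$. Since the reference space is arbitrary, (1) follows. ∎

*Lemma 5.* For $\rho\ge0$ and every partition $\mathcal B$,
$$\|P_{\mathcal B}\rho\|^2\le(3t)^{2t(|\mathcal B|-1)}\|J\rho\|^2.$$

*Proof.* We may assume $|\mathcal B|\ge2$. The Haar channel in dimension $d$ has Choi matrix $\Omega_d=\mathbb E(\mathrm{vec}(U)\mathrm{vec}(U)^\dagger)^{\otimes t}$. Its range is the symmetric subspace of $(\mathbb C^d\otimes\mathbb C^d)^{\otimes t}$; let $\Pi_d$ be the projector onto it.

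By Schur–Weyl duality and Schur orthogonality, the nonzero eigenvalues of $\Omega_d$ are $f_\lambda/m_\lambda$. Here $\lambda$ is a Young diagram with $t$ boxes and at most $d$ rows, and $f_\lambda,m_\lambda$ are the dimensions of the corresponding representations of the symmetric and unitary groups. The hook formulas give
$$f_\lambda/m_\lambda=t!\Big/\prod_{(i,j)\in\lambda}(d+j-i).$$
The product is at most $d(d+1)\cdots(d+t-1)\le d^t\,t!$. A column of height $h$ contributes at least $d(d-1)\cdots(d-h+1)\ge(d!)^{h/d}\ge(d/3)^h$ to it. Therefore
$$d^{-t}\Pi_d\le\Omega_d\le(3t)^td^{-t}\Pi_d.$$
Since $\bigotimes_{B\in\mathcal B}\Pi_{d_B}\le\Pi_{d_V}$, we get $P_{\mathcal B}\preceq(3t)^{t|\mathcal B|}J$. Thus
$$\|P_{\mathcal B}\rho\|^2\le(3t)^{t|\mathcal B|}\langle P_{\mathcal B}\rho,J\rho\rangle=(3t)^{t|\mathcal B|}\|J\rho\|^2.$$
Finally, $|\mathcal B|\le2(|\mathcal B|-1)$. ∎

### B. The effect of one gate

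The next lemma measures how well one gate joins two blocks. Its constants do not depend on $t$, and it will be essential that the second one is below $1/2$.

*Lemma 6.* Let $A,B$ be disjoint, $a\in A$, $b\in B$, and $e=\{a,b\}$. Then
$$\|P_e(P_AP_B-P_{A\cup B})\|^2\le16/17.$$
If $B=\{b\}$ and $|A|\ge7$, the bound improves to $0.49$.

*Proof.* Put $D=d_Ad_B$ and $H=U(d_A)\times U(d_B)$. The space $\mathcal M$ is a unitary representation of $U(D)$ in which scalars act trivially. The projectors above are averages of group elements, so they preserve each irreducible subspace. The operator in the statement vanishes on trivial subspaces, and $P_{A\cup B}$ vanishes on the others. It thus suffices to bound $\|P_e\psi\|^2$ for a unit vector $\psi$ that is fixed by $H$ and lies in a nontrivial irreducible subspace.

*Step 1: the Casimir operator.* In this proof, matrices on a space of dimension $d$ have the inner product $\operatorname{tr}(y^\dagger y')/d$. Let $\mathfrak a$ be the traceless matrices on $A$, and put $N_A=d_A^2-1$ and $\mu=q^2-1$. Choose a Hermitian orthonormal basis $h_1,\dots,h_{N_A}$ of $\mathfrak a$ whose first $\mu$ elements act only on $a$. Define $\mathfrak b$, $N_B$ and $g_j$ in the same way for $B$. The completeness relation $\sum_ih_iyh_i=d_A\operatorname{tr}(y)I-y$ gives, for $y\in\mathfrak a$,
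$$\sum_ih_i^2=N_AI,\qquad\sum_i[[y,h_i],h_i]=2d_A^2y,\qquad\sum_{i,k}\|[h_i,h_k]\|^2=2d_A^2N_A.\tag{4}$$

Let $X$ be the complex-linear Lie algebra representation. It preserves commutators and adjoints, and $X(h\otimes I)\psi=X(I\otimes g)\psi=0$. Write $X_{ij}=X(h_i\otimes g_j)$. The sum of $X(y)^2$ over a Hermitian orthonormal basis of all $D\times D$ matrices is the Casimir scalar
$$c=D\sum_{k=1}^D\lambda_k(\lambda_k+D+1-2k),$$
where $\lambda$ is the highest weight. Hence $\sum X_{ij}^2\le c$ and $\sum X_{ij}^2\psi=c\psi$. Since $\mathfrak a\otimes\mathfrak b$ is irreducible under $H$, Schur's lemma gives
$$\|X(y)\psi\|^2=\frac{c\,\|y\|^2}{N_AN_B},\qquad y\in\mathfrak a\otimes\mathfrak b.\tag{5}$$

We claim that
$$c\ge4D(D-1).\tag{6}$$
The partial sums $z_k=\lambda_1+\dots+\lambda_k$ form a nonzero concave integer sequence with $z_0=z_D=0$. So $z_k\ge1$ for $0<k<D$, and summation by parts gives $c/D=\sum\lambda_k^2+2\sum z_k$. If $z_k=1$ for some $2\le k\le D-2$, concavity forces $\lambda=(1,0,\dots,0,-1)$. This is the adjoint representation, which has no $H$-fixed vector because $H$ acts irreducibly on $\mathbb C^D$. Hence $z_k\ge2$ for all such $k$. Then $\sum z_k\ge2D-4$ and $\sum\lambda_k^2\ge\sum|\lambda_k|\ge4$, which proves (6).

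*Step 2: a test operator.* Let $T=\sum_{i,j\le\mu}X_{ij}^2$. The generators in $T$ act on $e$, so $TP_e=0$. By the Cauchy–Schwarz inequality and (5),
$$1-\|P_e\psi\|^2\ge\frac{\langle\psi,T\psi\rangle^2}{\|T\psi\|^2},\qquad\langle\psi,T\psi\rangle=\frac{\mu^2c}{N_AN_B}.\tag{7}$$

*Step 3: averaging over $H$.* In $\mathfrak a\otimes\mathfrak a$, put $\tau_A=\sum_{i\le\mu}h_i\otimes h_i$ and $\omega_A=\sum_ih_i\otimes h_i$. Let $\Sigma_A$ be the average of $|\tau_A\rangle\langle\tau_A|$ under the action of $U(d_A)$. We show that
$$\Sigma_A\le\frac{\mu^2}{N_A^2}\big(|\omega_A\rangle\langle\omega_A|+\sigma_AI\big),\qquad\sigma_A=\begin{cases}0,&|A|=1,\\[2pt]\dfrac{2d_A}{3(d_A-3)},&|A|\ge2.\end{cases}\tag{8}$$

If $|A|=1$, then $\tau_A=\omega_A$ and (8) is immediate. Otherwise, write $d=d_A\ge4$. Let $F$ exchange the factors of $\mathbb C^d\otimes\mathbb C^d$, and let $F_a$ exchange only the two copies of $a$. Then $\tau_A=qF_a-I$ commutes with $F$, and
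$$\operatorname{tr}\tau_A^2=\mu d^2,\qquad\operatorname{tr}(\tau_A^2F)=-\mu d.$$
Its restrictions to the symmetric ($+$) and antisymmetric ($-$) subspaces therefore have squared norms $\mu(d\mp1)/(2d)$.

The operators on each of these subspaces decompose into a trivial representation, an adjoint representation, and one further irreducible representation $\mathcal U_\pm$. The spaces $\mathcal U_\pm$ are inequivalent and have dimensions $d^2(d\mp1)(d\pm3)/4$. The vector $\tau_A$ has no adjoint component, since it is fixed by $U(q)\times U(d/q)$, which acts irreducibly on $\mathbb C^d$. Its invariant component is $(\mu/N_A)\omega_A$. By Schur orthogonality, the remaining part of $\Sigma_A$ is a scalar on each $\mathcal U_\pm$, at most
$$\frac{\mu(d\mp1)}{2d\,\dim\mathcal U_\pm}=\frac{2\mu}{d^3(d\pm3)}.$$
Since $N_A^2\le d^4$ and $\mu\ge3$, (8) follows.

The linear map $\Lambda(h\otimes h'\otimes g\otimes g')=X(h\otimes g)X(h'\otimes g')\psi$ is $H$-equivariant, and $T\psi=\Lambda(\tau_A\otimes\tau_B)$. Thus $\|T\psi\|^2=\operatorname{tr}\big(\Lambda^\dagger\Lambda(\Sigma_A\otimes\Sigma_B)\big)$. Using (8) and $\Lambda(\omega_A\otimes\omega_B)=c\psi$, we obtain
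$$\frac{\|T\psi\|^2}{\langle\psi,T\psi\rangle^2}\le1+\frac{\sigma_AQ_A+\sigma_BQ_B+\sigma_A\sigma_BQ}{c^2},\tag{9}$$
where
$$Q=\sum_{i,j,k,l}\|X_{ij}X_{kl}\psi\|^2\le c^2,\qquad Q_A=\sum_{i,k}\Big\|\sum_jX_{ij}X_{kj}\psi\Big\|^2,$$
and $Q_B$ is defined symmetrically.

*Step 4: the bound on $Q_A$.* Consider the array $v_{ijkl}=X_{ij}X_{kl}\psi$. Let $\pi$ exchange the indices $j,l$, and let $\pi'$ exchange $i,k$. Expanding the square and commuting the two middle factors gives
$$Q_A=\langle\pi v,v\rangle+\sum_{j,k,l}\Big\langle X_{kj}\psi,\sum_i[X_{ij},X_{il}]X_{kl}\psi\Big\rangle.$$
By (4), $\sum_i[X_{ij},X_{il}]=N_AX(I\otimes[g_j,g_l])$. This operator annihilates $\psi$, so it maps $X_{kl}\psi$ to $N_AX(h_k\otimes[[g_j,g_l],g_l])\psi$. By (4) again, the last sum equals $2N_Ad_B^2c$.

Since $\pi,\pi'$ are commuting unitary involutions,
$$\langle\pi v,v\rangle=Q-\tfrac12\|(1-\pi)v\|^2\le c^2-\tfrac18\|(1+\pi')(1-\pi)v\|^2.$$
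The entries of $(1+\pi')(1-\pi)v$ are
$$\big([X_{ij},X_{kl}]+[X_{kj},X_{il}]\big)\psi=X\big(y_{ik}\otimes[g_j,g_l]\big)\psi,\qquad y_{ik}=h_ih_k+h_kh_i-2\delta_{ik}I\in\mathfrak a.$$
By (4) and the parallelogram law,
$$\sum_{i,k}\|y_{ik}\|^2=4N_A^2-2d_A^2N_A-4N_A=2N_A(d_A^2-4).$$
Then (4) and (5) give $\|(1+\pi')(1-\pi)v\|^2=4cd_B^2(d_A^2-4)$. Collecting terms and using (6),
$$Q_A\le c^2+\tfrac32cD^2\le c^2\Big(1+\frac{3D}{8(D-1)}\Big).\tag{10}$$
The same bound holds for $Q_B$.

In all cases $\sigma_A,\sigma_B\le8/3$ and $Q_A,Q_B\le3c^2/2$, so (9) is less than $17$. If $B=\{b\}$ and $|A|\ge7$, then $\sigma_B=0$, $d_A\ge128$ and $D\ge256$, so (9) is at most $1+0.683\cdot1.377<1.95$. Both claims now follow from (7). ∎

We restate Lemma 6 for partitions. A pair $e=\{a,b\}$ *crosses* $\mathcal B$ if $a$ and $b$ lie in different blocks $A$ and $B$. We label them so that $|A|\ge|B|$. Define three modifications of $\mathcal B$, discarding empty blocks:

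- $\mathcal B^+$ merges $A$ and $B$;
- $\mathcal B^\circ$ moves $b$ into $A$;
- $\mathcal B^-$ makes $a$ and $b$ singletons.

*Corollary 7.* If $e$ does not cross $\mathcal B$, then $P_eP_{\mathcal B}P_e=P_{\mathcal B}$. Otherwise,
$$P_eP_{\mathcal B}P_e\le\tfrac1{17}P_{\mathcal B^+}+\tfrac{16}{17}P_{\mathcal B^-},\tag{11}$$
and, if $|A|\ge7$,
$$P_eP_{\mathcal B}P_e\le0.51\,P_{\mathcal B^\circ}+0.49\,P_{\mathcal B^-}.\tag{12}$$

*Proof.* The first claim follows from Observation 1. The positive operator $P_e(P_AP_B-P_{A\cup B})P_e$ has norm at most $16/17$. Its range lies in that of the projector
$$P_{A\setminus\{a\}}P_{B\setminus\{b\}}P_{\{a\}}P_{\{b\}}-P_{A\cup B},$$
so it is at most $16/17$ times this projector. Adding $P_{A\cup B}$ and multiplying by the projectors of the other blocks gives (11). For (12), first make $b$ a singleton, which increases $P_{\mathcal B}$. Then repeat the argument for the blocks $A$ and $\{b\}$. ∎

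### C. The effect of one round

Corollary 7 defines a Markov chain on partitions. The chain reads the pairs of the circuit *backwards in time*. A pair that does not cross the current partition leaves it unchanged. At a *crossing step*, the chain moves with the probabilities in (12) if $|A|\ge50$ and $|B|<40$, and with those in (11) otherwise.

We measure its progress by a weighted count of blocks. Put
$$u_1=0,\qquad u_k=\min\{1,100^{k-50}\}\ \ (k\ge2),\qquad\varphi(k)=\sum_{i\le k}(1-u_i),$$
and let $\Psi(\mathcal B)=\sum_{B\in\mathcal B}\varphi(|B|)-\varphi(n)$. Merging blocks of sizes $x\ge y$ lowers $\Psi$ by $\sum_{i\le y}(u_{x+i}-u_i)$, which lies between $u_{x+1}$ and $50$. Since $\Psi(\{V\})=0$,
$$u_2(|\mathcal B|-1)\le\Psi(\mathcal B)\le50(|\mathcal B|-1).\tag{13}$$
We fix the constants $\alpha=u_2/60$, $\theta_0=\alpha/2500$, and $\eta=\alpha\beta/100$.

*Lemma 8.* Run the chain through round $m$, starting from $\mathcal B$. Let $\mathcal B'$ be the final partition and $Y$ the number of crossing steps. Then
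$$\mathbb E[K_m^\dagger P_{\mathcal B}K_m]\le\mathbb E P_{\mathcal B'},\tag{14}$$
and, for $0\le\theta\le\theta_0$,
$$\mathbb E\exp\big(\theta(\Psi(\mathcal B')+\alpha Y/2)\big)\le\exp\big(\theta(1-\eta)\Psi(\mathcal B)\big).\tag{15}$$

*Proof.* Repeated use of Corollary 7 gives (14). For (15), let $\Delta$ be the change of $\Psi$ at a crossing step with block sizes $x\ge y$. Moving to $\mathcal B^-$ gives $\Delta=u_x+u_y$. There are three cases.

1. If $x<50$, then $u_y\le u_x\le u_{x+1}/100$. So $\mathbb E\Delta\le-u_{x+1}(1/17-1/50)\le-u_2/30$.
2. If $x\ge50$ and $y\ge40$, merging lowers $\Psi$ by $\varphi(y)\ge39$. So $\mathbb E\Delta\le-39/17+2<-1/4$.
3. If $x\ge50$ and $y<40$, moving to $\mathcal B^\circ$ gives $\Delta=u_y-1$. So $\mathbb E\Delta=u_y-0.02<-0.01$.

In every case $\mathbb E\Delta\le-2\alpha$ and $|\Delta|\le50$. Using $\exp(z)\le1+z+z^2$ for $|z|\le1$, we get
$$\mathbb E\exp(\theta\Delta)\le1-2\alpha\theta+2500\theta^2\le\exp(-\alpha\theta).$$
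Hence, conditionally on the pairs of the round,
$$\mathbb E\exp\big(\theta(\Psi(\mathcal B')+\alpha Y)\big)\le\exp(\theta\Psi(\mathcal B)).\tag{16}$$

We now use connectivity. Let $\mathcal C_j$ be obtained from $\mathcal B$ by merging along the first $j$ pairs read. By induction, the state of the chain after $j$ pairs refines $\mathcal C_j$. Every pair that merges two blocks of $\mathcal C_{j-1}$ is therefore a crossing step, so $Y\ge r_m(\mathcal B)$. By (16), the left side of (15) is at most
$$\exp(\theta\Psi(\mathcal B))\;\mathbb E\exp(-\theta\alpha\,r_m(\mathcal B)/2).$$
By Jensen's inequality, Assumption 1 and (13), the last expectation is at most $\exp(-\theta\eta\Psi(\mathcal B))$. ∎

Now start the chain at $\mathcal S$ and run it through $s\ge1$ consecutive rounds. Let $\mathcal B_s$ be the result, and let $Y_s$ count the crossing steps in the last round read. Applying (15) with $\theta_0,\theta_0(1-\eta),\dots$ gives
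$$\mathbb E\exp\big(\theta_0(\Psi(\mathcal B_s)+\alpha Y_s/2)\big)\le\exp\big(50\theta_0n(1-\eta)^s\big).\tag{17}$$
In particular, $\mathbb E\Psi(\mathcal B_s)\le50n(1-\eta)^s$.

Let $\mathcal K$ be the channel of these $s$ rounds, including the factor $P_{\mathcal S}$. If $J\rho=0$, convexity and (14) give
$$\|\mathcal K\rho\|^2\le\mathbb E\|P_{\mathcal B_s}\rho\|^2\le\mathbb P(\mathcal B_s\ne\{V\})\,\|\rho\|^2.$$
By (13) and Markov's inequality,
$$\|\mathcal K-J\|^2\le(50/u_2)\,n(1-\eta)^s.\tag{18}$$

### D. Proof of the quadratic estimate (3)

Fix $\rho\ge0$ with $\|J\rho\|=1$, and define
$$W_m(\mathcal B)=\mathbb E\|P_{\mathcal B}K_m\cdots K_1\rho\|^2,\qquad\kappa=\frac{2t\log(3t)}{u_2},\qquad\gamma=\frac{\eta\theta_0}{\kappa}.$$
The operator $K_m\cdots K_1\rho$ is positive and has the same image under $J$ as $\rho$. Lemma 5 and (13) therefore give
$$W_m(\mathcal B)\le\exp(\kappa\Psi(\mathcal B)).\tag{19}$$
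By (14) and independence of the rounds,
$$W_m(\mathcal B)\le\mathbb E\,W_{m-1}(\mathcal B').\tag{20}$$
We cannot simply insert (19) at the end of the chain, since $\kappa$ is much larger than $\theta_0$. We instead use (19) in every round, with the small weight $\gamma$.

*Lemma 9.* Suppose that the chain, started at $\mathcal B$ and run through rounds $L,\dots,1$, ends almost surely in a partition with $\Psi\le\Psi^\star$. Then
$$\log W_L(\mathcal B)\le\theta_0\Psi(\mathcal B)+\kappa\Psi^\star(1-\gamma)^L.$$

*Proof.* Let $\mathcal R_m$ be the set of partitions that have positive probability after reading rounds $L,\dots,m+1$. Put $b_m=\kappa\Psi^\star(1-\gamma)^m$. We show by induction that $\log W_m\le b_m+\theta_0\Psi$ on $\mathcal R_m$.

For $m=0$ this follows from (19). If it holds for $m-1$, then (20) and (15) give
$$\log W_m\le b_{m-1}+\theta_0(1-\eta)\Psi\quad\text{on }\mathcal R_m.$$
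Average this inequality and $\log W_m\le\kappa\Psi$ with weights $1-\gamma$ and $\gamma$. Since $\gamma\kappa=\eta\theta_0$, the result is at most $b_m+\theta_0\Psi$. Finally, $\mathcal R_L=\{\mathcal B\}$. ∎

To complete the proof of Theorem 3, take $\Psi^\star=50n$ and $L=\lceil\gamma^{-1}\log n\rceil$. Lemma 9 gives $\log W_L\le\theta_0\Psi+50\kappa$ for all partitions. With $s_1=\lceil\eta^{-1}\log n\rceil$, inequalities (20) and (17) give
$$W_{L+s_1}(\mathcal S)\le\exp(51\kappa).$$
By convexity, the channel $\mathcal E'$ of the first $L+s_1$ rounds satisfies $\|\mathcal E'\rho\|^2\le\exp(51\kappa)$. Let $\mathcal K$ be the channel of the remaining $s_2$ rounds. Since $\mathcal E-J=(\mathcal K-J)\mathcal E'$, (18) yields (3) as soon as
$$s_2\ge\eta^{-1}\big(51\kappa+\log(50n/(u_2\epsilon))\big).$$
The total number of rounds is $O\big(\beta^{-1}(t\log(2t)\log n+\log(1/\epsilon))\big)$.

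The adjoint of the channel of a circuit is the channel of the reversed layout, which also satisfies Assumption 1. We split a circuit with twice this many rounds into halves, attach $P_{\mathcal S}$ to both, and apply Lemma 4. This proves Theorem 3. ∎

## IV. Circuit size via min-cut: Gossip and link failure layouts

We now place the gates according to the two random network models of [1]. For a graph with edge weights, the min-cut value is the least total weight of the edges leaving a nonempty proper subset of $V$. We abbreviate $M_0=t\log(2t)\log n+\log(1/\epsilon)$.

### A. Gossip layout

Each gate acts on an independently drawn pair, which equals $e$ with probability $p_e$. Uniform probabilities on the edges of a graph give the graph-sampled circuits of [3], [7]. Let $w>0$ be the min-cut value for the weights $p_e$.

*Lemma 10.* A circuit with $O(M_0/w)$ gates satisfies (1). Conversely, if $t\ge2$ and a circuit with $s$ gates satisfies (1), then $\epsilon\ge(1-w)^s$.

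*Proof.* Starting from $\mathcal B$, merge blocks along the sampled pairs, and let $Z_j+1$ be the number of blocks after $j$ pairs. If $Z_j\ge1$, every block has outgoing weight at least $w$. The next pair thus causes a merger with probability at least $Z_jw/2$. For $z\in[0,1]$, the bound $1-\exp(-z)\ge z/2$ gives
$$\mathbb E[\exp(zZ_{j+1})\mid\text{first }j\text{ pairs}]\le\exp\big(z(1-w/4)Z_j\big).$$
After $k=\lceil4/w\rceil$ pairs, $\mathbb E\exp(Z_k)\le\exp(Z_0/2)$. Rounds of $k$ gates therefore satisfy Assumption 1 with $\beta=1/2$, and Theorem 3 applies.

For the converse, let $A$ be one side of a minimum cut, and let $F_A$ exchange the first two copies of the qudits in $A$. The operator $F_A-JF_A$ is nonzero, lies in the range of $P_{\mathcal S}-J$, and is fixed by every $P_e$ with $e$ not crossing the cut. Hence $\sum_ep_eP_e$ has a Hermitian eigenvector $y$ in this range, with eigenvalue $\lambda\ge1-w$. Then $(\mathcal E-J)y=\lambda^sy$. Applying (1) to the positive and negative parts of $y$ gives $\|(\mathcal E-J)y\|_1\le\epsilon\|y\|_1$ in trace norm. So $\epsilon\ge\lambda^s$. ∎

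The converse is the uncrossed-cut obstruction of [1]; a bound of this kind for the bridge graph appears in [3]. For $n\ge3$ we have $w\le2/3$. Thus, for $t\ge2$ and $\epsilon\le n^{-t\log(2t)}$, the required size is $\Theta(w^{-1}\log(1/\epsilon))$.

Every connection contains a gate across the minimum cut. The circuit in Lemma 10 therefore has $O(M_0)$ connections on average, which is the measure used in [3].

**Uniform sampling.** On a connected graph with edge set $E$, we have $w\ge1/|E|$. For fixed $t$ and $\epsilon$, $O(|E|\log n)$ gates suffice. On the complete graph $w=2/n$, and $O(n\log n)$ gates suffice.

### B. Link failure layout

At each time step, each edge $e$ independently receives a gate with probability $p_e<1$, in a fixed order. Let $w>0$ now be the min-cut value for the weights $-\log(1-p_e)$.

*Lemma 11.* The circuit satisfies (1) after $O(\lceil1/w\rceil M_0)$ time steps.

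*Proof.* Give edge $e$ a Poisson clock of rate $-\log(1-p_e)$. The edges used in $k$ steps have the law of those whose clock rings by time $k$. The count $Z$ from the preceding proof decreases at rate at least $Zw/2$. At time $k=\lceil4/w\rceil$, it is therefore stochastically dominated by a binomial variable with parameters $Z_0$ and $\exp(-2)$. So $\mathbb E\exp(Z_k)\le\exp(Z_0/2)$, and Theorem 3 applies with $\beta=1/2$. ∎

## V. Application: Additive depth for brickwork circuits

The product $t\log(2t)\log n$ in Theorem 3 arose from the choice $\Psi^\star=50n$ in Lemma 9. On a lattice, new blocks can appear only near existing cuts, and a much smaller choice is possible.

**Lattice model.** Let $G$ be a connected graph on $V$ whose edge set is the union of $\ell$ matchings. Each round applies these matchings in turn, as $\ell$ layers of gates. Assume that every ball of radius $j$ in $G$ has at most $(1+j)^\nu$ vertices. Brickwork circuits in any fixed dimension satisfy this with constant $\ell$ and $\nu$.

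*Theorem 12.* There are an absolute constant $C$ and a constant $C'$ depending only on $\ell,\nu$ such that (1) holds whenever
$$M\ge C'\,t\log^2(2t)+C\log(n/\epsilon).$$

*Proof.* Here $\beta=1$. Let $\partial\mathcal B$ be the set of edges of $G$ that cross $\mathcal B$. Along the chain, an edge can become crossing only at a crossing step with which it shares an endpoint. We use this fact twice.

First, run the chain from $\mathcal B$ through $L$ rounds. By induction over the layers, all crossing steps lie within distance $\ell L$ of the endpoints of $\partial\mathcal B$. They involve at most $2|\partial\mathcal B|(1+\ell L)^\nu$ vertices. Any two other vertices that start in a common block remain in a common block. Also, $|\mathcal B|-1\le|\partial\mathcal B|$ because $G$ is connected. By (13), Lemma 9 applies with
$$\Psi^\star=150\,|\partial\mathcal B|\,(1+\ell L)^\nu.$$
Since $\gamma$ is a constant multiple of $1/\kappa$, there is $L=O_{\ell,\nu}(\kappa\log\kappa)$ for which
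$$150\,\kappa(1+\ell L)^\nu(1-\gamma)^L\le\frac{\theta_0\alpha}{4\ell}.$$
For this $L$ and every $\mathcal B$,
$$\log W_L(\mathcal B)\le\theta_0\Big(\Psi(\mathcal B)+\frac{\alpha}{4\ell}|\partial\mathcal B|\Big).\tag{21}$$

Second, run the chain from $\mathcal S$ through rounds $L+s,\dots,L+1$. Every edge of $\partial\mathcal B_s$ either was crossing when it was read in the last of these rounds, or became crossing afterwards. In both cases it shares an endpoint with a crossing step of that round. Degrees are at most $\ell$, so $|\partial\mathcal B_s|\le2\ell Y_s$. By (20), (21) and (17),
$$W_{L+s}(\mathcal S)\le\mathbb E\exp\big(\theta_0(\Psi(\mathcal B_s)+\alpha Y_s/2)\big)\le\exp\big(50\theta_0n(1-\eta)^s\big).$$
This is at most $1+\epsilon$ once $s$ exceeds an absolute constant times $\log(n/\epsilon)$. Since $\|(\mathcal E-J)\rho\|^2=\|\mathcal E\rho\|^2-1\le W_{L+s}(\mathcal S)-1$, estimate (3) follows. It also holds for the reversed layout, and Lemma 4 completes the proof. ∎

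**Comparison with lower bounds.** Fix $q$ and let $2\le t\le q^n$. Reference [4] proves that a circuit of Haar two-qudit gates needs depth $\Omega(\log n)$ for its collision probability to be within a factor two of the Haar value. Hence (1) requires depth $\Omega(\log n)$.

A dimension count in the spirit of [2] gives the dependence on $t$. By (1), the Choi matrix of $\mathcal E$ has the same rank as that of $J$, which is at least $q^{2nt}/t!\ge q^{nt}$. For a fixed connected layout with $s$ gates, this rank is at most $(t+1)^{q^4s}$, because Choi rank is submultiplicative under composition. So the depth is $\Omega(t/\log t)$. In this range, for fixed $\epsilon$, Theorem 12 is optimal up to a factor $O(\log^3t)$ in its first term.

## VI. Conclusion

We showed that $O(t\log(2t)\log n+\log(1/\epsilon))$ connections make any circuit of Haar two-qudit gates a $t$-design in relative error. The proof dominates the circuit by a chain of partitions whose weighted block count contracts in every connection. For gossip and link failure layouts, this bounds the circuit size through a min-cut problem. For lattices, locality separates the roles of $t$ and $n$ and gives a nearly optimal additive depth. Whether an additive bound holds for every layout remains open.
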